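# Distinct solutions of a generic differential equation are algebraically independent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P(y,y',\dots,y^{(h)})=0$ be a generic differential equation of any order $h\ge1$ and any degree $d\ge2$. We prove that it is strongly minimal, and that distinct nonalgebraic solutions, together with their first $h-1$ derivatives, are algebraically independent. This holds for generic constant coefficients, for differentially independent coefficients, and for all power series in $1/t$ with algebraically independent constant terms. It settles two conjectures of DeVilbiss and Freitag arising from a question of Poizat. We also answer a question of Jaoui on algebraic relations between solutions of generic vector fields.

## 1. Introduction

Consider an equation
$$P(y,y',\dots,y^{(h)})=0, \tag{E}$$
where $P$ is absolutely irreducible of total degree $d$. Let $K_0$ be the differential field of characteristic zero generated by its coefficients.

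Call (E) *totally disintegrated* if the following holds for every differential field $L\supseteq K_0$ and every $m\geq 1$. Whenever $y_1,\dots,y_m$ are distinct solutions in a differential extension of $L$, none algebraic over $L$, the $mh$ elements
$$y_i^{(j)}\qquad(1\le i\le m,\ 0\le j<h)$$
are algebraically independent over $L$. The case $m=1$ is *strong minimality*.

Poizat [Po] asked in 1980 whether a general nonlinear equation is strongly minimal. DeVilbiss and Freitag [DF, §1] made two conjectures about generic equations of degree greater than one: they are strongly minimal, and any two solutions are independent.

### Previous results

* DeVilbiss and Freitag [DF] proved strong minimality for $h\ge2$ and $d\ge 2h+4$ when the coefficients are differentially independent. With [FJM2], their bound becomes $d\ge6$.
* For constant coefficients, Jaoui proved that generic polynomial *vector fields* are strongly minimal and geometrically trivial. He treated the plane in degree at least $3$ in [J1], which is often quoted as the order two case of Poizat's question. He treated all dimensions and degrees at least $2$ in [J2]. These results leave open whether two distinct solutions can be related, and he asks this in [J2, §1.5].
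* Freitag, Jaoui and Moosa [FJM1] showed that total disintegration can be tested on three solutions if $h\ge 2$, and on two if the coefficients are constant.
* Independence of distinct solutions is known for various autonomous first order equations [HI] and for special second order families. The latter include the generic Painlevé equations [NP, N] and some Liénard equations [FJMN].

### New results

Call $P\in\mathbb C[[1/t]][Y_0,\dots,Y_h]$ of degree $d$ *generic at infinity* if the constant terms of its $\binom{h+1+d}{d}$ coefficients are algebraically independent over $\mathbb Q$. The derivation is $d/dt$.

**Theorem A.** *Let $h\ge1$ and $d\ge2$. If $P$ is generic at infinity, then* (E) *is totally disintegrated.*

The bound on $d$ is sharp, since $d=1$ gives linear equations.

**Corollary B.** *Let $h\ge1$ and $d\ge2$. Equation* (E) *is strongly minimal and totally disintegrated if its coefficients are*

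1. *constants that are algebraically independent over $\mathbb Q$; or*
2. *differentially independent over $\mathbb Q$; or*
3. *polynomials in $\mathbb C[t]$ of a common degree, with algebraically independent leading coefficients.*

Case 2 proves both conjectures of [DF], and case 1 proves them for constant coefficients. Theorem A also gives explicit examples in every order. By the Lindemann–Weierstrass theorem, one can take coefficients $e^{\sqrt \ell}+r_\ell(t)$, where $\ell$ runs over distinct primes and the $r_\ell$ are arbitrary rational functions vanishing at infinity.

For the second theorem, let $n\ge2$ and let $\Xi$ be one of the two families of [J2]:

* the polynomial vector fields of degree at most $d$ on $X_0=\mathbb A^n$, with $d\ge2$;
* the space $H^0(X,T_X(dH))$ of vector fields on $X_0=X\setminus H$, where $X$ is a smooth projective $n$-fold, $H$ is a smooth hyperplane section, and $d$ is large.

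Here "generic" means generic over a countable algebraically closed field of definition $C_0\subset\mathbb C$.

**Theorem C.** *If $v\in\Xi$ is generic, then any $m$ distinct nonconstant solutions of $v$ generate a field of transcendence degree $mn$ over $\mathbb C$. If $(v,v')\in\Xi\times\Xi$ is generic, then there is no generically finite-to-finite correspondence between $v$ and $v'$.*

In Jaoui's terminology, both families are multidimensional with trivial internal structure. This answers his question.

### Method

We adapt the argument of Nagloo and Pillay [NP]. They observe that a relation between solutions of a generic equation persists on a Zariski open set of parameters. It can therefore be tested on any Zariski dense set of special parameters. They choose parameters with a unique algebraic solution, which the relation must send to another algebraic solution.

In our argument, equilibria play the part of algebraic solutions. A relation sends an equilibrium to an equilibrium, and each equilibrium is singled out by its eigenvalues. The relation therefore induces a local symmetry. Our special parameters are those at which one eigenvalue is an integer multiple of another. Specializing to all of them forces the symmetry to be trivial.

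The use of singular points and residues to exclude invariant subvarieties comes from foliation theory [B, CP]. Jaoui applied nonresonant singular points to minimality in [J1, J2]. Theorem C uses the main theorems of [J2], while Theorem A does not.

## 2. Relations near an equilibrium

Put $s=1/t$, $R=\mathbb C[[s]]$, $K=\mathbb C((s))$ and $\delta=d/dt$, so that $\delta s=-s^2$. This section also applies with $R=K=\mathbb C$ and $s=0$.

A *marked system* consists of a smooth $R$-scheme $\mathcal X$ of relative dimension $n$, a closed point $p$ of its special fibre $V$, and an extension of $\delta$ to $\mathcal O_{\mathcal X,p}$ that preserves the maximal ideal $\mathfrak m$. It induces a vector field $v$ on $V$ near $p$, vanishing at $p$. We require that the eigenvalues $\alpha_1,\dots,\alpha_n$ of $v$ at $p$ be linearly independent over $\mathbb Q$.

An *algebraic symmetry* of $v$ at $p$ is a formal automorphism of $(V,p)$ that commutes with $v$ and is given by algebraic power series.

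The generalized eigenspaces of $\delta$ grade the algebras $\mathcal O_{\mathcal X,p}/\mathfrak m^N$, compatibly in $N$. We call the eigenvalue the *weight*. The element $s$ has weight $0$. Lifting eigenvectors gives formal coordinates $\xi_j$ of weight $\alpha_j$, and the whole part of weight $\alpha_j$ is $R\xi_j$. This yields the Poincaré–Dulac form
$$\widehat{\mathcal O}_{\mathcal X,p}=R[[\xi_1,\dots,\xi_n]],\qquad \delta\xi_j=b_j\xi_j,\qquad b_j\in R. \tag{2.1}$$

A $\delta$-stable ideal contains the weight components of its elements, because it is closed and this holds modulo each $\mathfrak m^N$. The same is true on a product of marked systems. In (2.1), each weight component is an element of $R$ times a monomial. Hence:

**(2.2)** *A $\delta$-stable prime ideal of $R[[\xi_1,\dots,\xi_n]]$ that meets $R$ trivially is generated by a subset of the $\xi_j$.*

Now take marked systems $(\mathcal X_i,p_i)$, $1\le i\le m$, of relative dimension $n$. Let $\mathcal O$ be the local ring of their product over $R$ at $e=(p_1,\dots,p_m)$, and let $A=R[[\xi_{ij}]]$ be its completion.

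Let $z=(z_1,\dots,z_m)$ be a point of the product with values in a differential extension of $K$. We say that $z$ *passes through* $e$ if its Zariski closure $\mathcal Z$ contains $e$ and the evaluation $\mathcal O\to K(z)$ commutes with $\delta$. A subfamily $(z_i)_{i\in\Sigma}$ is *independent* if it has transcendence degree $n|\Sigma|$ over $K$.

In Lemmas 2.1–2.3 we assume that $z$ passes through $e$. Let $I$ be the kernel of the evaluation, and fix a minimal prime $J$ over $IA$. Flatness gives $J\cap\mathcal O=I$, and in particular $J\cap R=0$. Excellence gives $\dim A/J=\dim\mathcal O/I$. Every derivation that preserves $IA$ also preserves $J$, by [S]. In particular $\delta J\subseteq J$.

**Lemma 2.1.** *If $(z_i)_{i\in\Sigma}$ is independent, then $J\cap R[[\xi_{ij}:i\in\Sigma]]=0$.*

*Proof.* Choose étale coordinates $x_{ij}$ on $\mathcal X_i$ centred at $p_i$. For $i\in\Sigma$, the derivation $\partial/\partial x_{ij}$ of $K(z_l:l\in\Sigma)$ extends to $K(z)$. After multiplication by some $g\in\mathcal O\setminus I$, the extension is induced by an $R$-derivation of $\mathcal O$ that preserves $I$, and hence $J$.

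Since $g\notin J$, the intersection in the statement is stable under all $\partial/\partial x_{ij}$ with $i\in\Sigma$. If it contained a nonzero series, some iterated derivative of that series would be a unit times a nonzero element of $R$. This contradicts $J\cap R=0$. ∎

**Lemma 2.2.** *Suppose that $(z_1)$ and $(z_2,\dots,z_m)$ are each independent. Suppose also that the $\mathbb Q$-span of the eigenvalues at $p_1$ meets the span of those at $p_2,\dots,p_m$ trivially. Then $z$ is independent.*

*Proof.* A nonzero weight component in $A$ is a monomial in the $\xi_{1j}$ times a nonzero series in the other variables. By Lemma 2.1, neither factor lies in $J$. So $J=0$, and therefore $I=0$. ∎

**Lemma 2.3.** *Let $m=2$, let both marked systems equal $(\mathcal X,p)$, and let $z_1$ and $z_2$ each have transcendence degree $n$. Suppose that $(p,p)$ is isolated in $\mathcal Z\cap(\{p\}\times V)$, and that the identity is the only algebraic symmetry of $v$ at $p$. Then $z_1=z_2$.*

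*Proof.* Let $\xi$ and $\eta$ be the two copies of the coordinates (2.1). Since $(p,p)$ is isolated in the fibre, $A/J$ is finite over $R[[\xi]]$. By Lemma 2.1, $R[[\xi]]$ embeds in it.

Take a monic polynomial in $\eta_j$ over $R[[\xi]]$ that lies in $J$, say of degree $N$. Its component of weight $N\alpha_j$ is
$$\eta_j^N+r_1\xi_j\eta_j^{N-1}+\dots+r_N\xi_j^N\in J,\qquad r_i\in R.$$
So the element $c_j=\eta_j/\xi_j$ of $\operatorname{Frac}(A/J)$ is algebraic over $K$. It is nonzero by Lemma 2.1, and $\delta c_j=0$ by (2.1). Hence $c_j\in\mathbb C^*$, and $J=(\eta_j-c_j\xi_j:1\le j\le n)$.

The graph of $\xi_j\mapsto c_j\xi_j$ lies in the special fibre of $\mathcal Z$, which has dimension $n$. This map is therefore an algebraic symmetry, so all $c_j=1$. Thus $I$ is the ideal of the diagonal. ∎

A derivation $D$ of a valued field $(E,\nu)$ is *monotone* if $\nu(Df)\ge\nu(f)$ for all $f$. We recall a known fact (see [ADH, Chapter 6]).

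**Lemma 2.4.** *Let $E'/E$ be a finite extension of discretely valued fields of residue characteristic zero. A monotone derivation $D$ of $E$ remains monotone on $E'$.*

*Proof.* By continuity we may pass to completions. The valuation ring of $E'$ is then obtained from that of $E$ in two steps. First adjoin a root $a$ of a monic polynomial with separable reduction. Then adjoin a root $\varpi$ of a uniformizer. Differentiating the two defining equations shows that $Da$ and $D\varpi/\varpi$ are integral, which implies monotonicity. ∎

## 3. Specialization to resonant parameters

Let $v$ be a formal vector field in $n\ge2$ variables that vanishes at $0$, with eigenvalues $\alpha_1,\dots,\alpha_n$. It acts on $M_k=\mathfrak m/\mathfrak m^{k+1}$ with eigenvalues $\gamma\cdot\alpha$, where $\gamma\in\mathbb N^n$ and $1\le|\gamma|\le k$.

Suppose that $\alpha_j=k\alpha_i$, with $i\ne j$ and $k\ge2$. We call this resonance *obstructed* if $\alpha_i$ is a simple eigenvalue on $M_k$ and the generalized eigenspace of $\alpha_j$ is a single Jordan block of size two. The multiplicities involved are then as small as possible. So this is a Zariski open condition on the $k$-jet, among fields with $\alpha_j=k\alpha_i$.

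When the resonance is obstructed, there are $\xi,\eta\in M_k$ with nonzero linear parts such that
$$v\xi=\alpha_i\xi,\qquad v\eta=\alpha_j\eta+\xi^k. \tag{3.1}$$

**Lemma 3.1.** *Let $k\ge2$, and let $\alpha_3,\dots,\alpha_n$ be negative reals such that $1,\alpha_3,\dots,\alpha_n$ are linearly independent over $\mathbb Q$. Put*
$$\chi(T)=(T-1)(k-T)\prod_{l\ge3}(T-\alpha_l).$$
*Let $v$ be the vector field of the equation $\chi(d/dt)\,y=y^2$, in the coordinates $y,\dots,y^{(n-1)}$. Then the resonance between $\alpha_1=1$ and $\alpha_2=k$ is obstructed.*

*Proof.* On $M_k$ the eigenvalue $\alpha_2$ has multiplicity two, and the other $\alpha_l$ are simple. If the resonance were not obstructed, $v$ would therefore be linearizable modulo $\mathfrak m^{k+1}$.

Restricting to the first axis would give $y=\sum_{l\ge1}a_lu^l$ with $a_1\ne0$ and
$$\chi(u\,d/du)\,y\equiv y^2\pmod{u^{k+1}}.$$
Rescale $u$ so that $a_1=1$. Then $\chi(l)a_l=\sum_{0<i<l}a_ia_{l-i}$ for $l\le k$. Since $\chi(l)>0$ for $1<l<k$, all of $a_1,\dots,a_{k-1}$ are positive. For $l=k$ the left side is zero and the right side is positive, a contradiction. ∎

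**Lemma 3.2.** *Let $a(x)$ and $b(x)$ be branches of nonzero algebraic functions, defined for large real $x$. If $b(k)=a(k)^k$ for all large integers $k$, then $a=1$.*

*Proof.* Put $G=x\log a-\log b$, using continuous branches. Then $G(k)\in2\pi i\mathbb Z$ for large $k$. The function $G''$ is algebraic and is $O(1/x)$. So the second differences
$$G(k+2)-2G(k+1)+G(k)=\int_0^1\!\!\int_0^1G''(k+u+u')\,du\,du'$$
tend to zero, and hence vanish for large $k$.

If $G''\neq0$, then $G''\sim cx^{-e}$ with $c\ne0$, and the second differences are asymptotic to $ck^{-e}$. Hence $G''=0$. Thus $G'=\log a+xa'/a-b'/b$ is constant, so $\log a$ is algebraic. This forces $a$ to be constant. Finally, $a=b(k+1)/b(k)\to1$. ∎

The next proposition is our version of the Nagloo–Pillay specialization argument.

**Proposition 3.3.** *Let $C_0\subset\mathbb C$ be algebraically closed, and let $S$ be an irreducible affine $C_0$-variety. Let $v$ be a formal vector field in $n\ge2$ variables, vanishing at $0$, with coefficients in $C_0[S]$. Suppose that its eigenvalues $\alpha_1,\dots,\alpha_n$ lie in $C_0[S]$ and are algebraically independent over $C_0$. Assume:*

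**(R)** *For all $i\ne j$ and $k\ge2$, the hypersurface $\alpha_j=k\alpha_i$ in $S(\mathbb C)$ is irreducible and contains a point where this resonance is obstructed.*

*Regard $v$ as a complex vector field through a $C_0$-embedding $C_0[S]\subset\mathbb C$. Then:*

(a) *no smooth invariant formal subvariety of dimension $r$, with $0<r<n$, is the graph of algebraic power series;*

(b) *the only algebraic symmetry of $v$ is the identity.*

*Proof.* By Eisenstein's theorem, the coefficients of finitely many algebraic power series lie in a finitely generated ring. This holds in several variables: such series are defined on an étale neighbourhood, to which the implicit function theorem applies.

So in either case the object in question is defined over a finitely generated $C_0[S]$-algebra $\Lambda\subset\mathbb C$. After localizing, we may assume that the $\alpha_l$ are units in $\Lambda$ and that $S'=\operatorname{Spec}\Lambda\to S$ is flat. Invariance and commutation are identities between coefficients, so they hold at every point of $S'(\mathbb C)$.

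For $i\ne j$, the set $H_k=\{\alpha_j=k\alpha_i\}\subset S'(\mathbb C)$ is nonempty for all large $k$, because $\alpha_j/\alpha_i$ is nonconstant. The map $S'\to S$ is universally open. So by (R), the obstructed points are dense in $H_k$.

(a) Let $\Gamma$ be such a subvariety. The eigenvalues of $v|_\Gamma$ are the $\alpha_l$ with $l$ in a proper nonempty subset $\Sigma$. Choose $i\in\Sigma$ and $j\notin\Sigma$, and specialize to an obstructed point of some $H_k$.

On $\mathfrak m_\Gamma/\mathfrak m_\Gamma^{k+1}$ the eigenvalue $\alpha_j$ has multiplicity one, since $j\notin\Sigma$. Thus $v-\alpha_j$ kills the image of $\eta$. By (3.1), the image of $\xi^k$ is zero. But $\xi|_\Gamma$ has nonzero linear part, since $i\in\Sigma$ and $\alpha_i$ is simple. As $\Gamma$ is smooth, this is a contradiction.

(b) Let $\varphi$ be an algebraic symmetry. Enlarging $\Lambda$, we may assume that the linear parts of $v$ and $\varphi$ are simultaneously diagonalizable over $\Lambda$. Let $c_1,\dots,c_n\in\Lambda^*$ be the eigenvalues of $\varphi$.

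At an obstructed point of $H_k$, the operator $\varphi^*$ commutes with $v$ on the Jordan block spanned by $\xi^k$ and $\eta$. It therefore has a single eigenvalue on this block, which gives
$$c_j=c_i^{\,k}.$$
By density, this holds on all of $H_k$, for every $k\ge2$.

Through any point of $S'(\mathbb C)$ there is an irreducible curve on which $x=\alpha_j/\alpha_i$ is nonconstant. Lemma 3.2 gives $c_i=1$ on that curve. So $\varphi$ has identity linear part. Since $\varphi^*$ preserves each line $\mathbb C\xi_l$ in (2.1), $\varphi$ is the identity. ∎

## 4. The equation at infinity

### Equilibria

Let $P$ be generic at infinity. Let $Q(U,Y_0,\dots,Y_h)$ be the homogenization of $P|_{s=0}$, and put $Q_i=\partial Q/\partial Y_i$. The hypersurface $V=\{Q=0\}\subset\mathbb P^{h+1}$ is smooth. Put $V_\infty=V\cap\{U=0\}$.

The point $o=[0:\dots:0:1]$ does not lie on $V$. So the projection $\pi:\mathbb P^{h+1}\setminus\{o\}\to\mathbb P^h$ that forgets $Y_h$ is finite on $V$. The operator
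$$\sigma=\sum_{i<h}Y_{i+1}\,\partial/\partial Y_i$$
defines a regular section of $\pi^*T_{\mathbb P^h}$. Where $Q_h\ne0$, the map $\pi|_V$ is étale, and $\sigma$ defines a vector field $v$ on $V$.

Let $z$ be a point of $V$ with values in a differential extension of the constant field $\mathbb C$. Call $z$ *horizontal* if $\delta(f(\pi z))=(\sigma f)(z)$ for all local functions $f$ on $\mathbb P^h$. It suffices to check this on the coordinates of one affine chart.

An irreducible closed subvariety of $V$ is *invariant* if it is the Zariski closure of a horizontal point. For subvarieties meeting $\{Q_h\ne0\}$, this is the usual invariance under $v$. The definition also covers possible singular solutions.

The zeros of $\sigma$ on $V$ are the *equilibria*. They are of two kinds:

* *finite* equilibria $[1:a:0:\dots:0]$, where $a$ is a root of $f_0(T)=Q(1,T,0,\dots,0)$;
* *infinite* equilibria $[0:1:\lambda:\dots:\lambda^h]$, where $\lambda$ is a root of $f_\infty(T)=Q(0,1,T,\dots,T^h)$.

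The only relation among the coefficients of $f_0$ and $f_\infty$ is that the leading coefficient of $f_0$ equals $f_\infty(0)$. So the $d+dh\ge4$ roots $a,\lambda$ are algebraically independent over $\mathbb Q$.

For an equilibrium $p$, written in the above coordinates, put $\chi_p(T)=\sum_{i=0}^hQ_i(p)T^i$. If $p$ is finite, put $\psi_p=\chi_p$. If $p$ is infinite, Euler's identity gives $\chi_p(\lambda)=0$, and we put $\psi_p=\chi_p/(T-\lambda)$. In that case $\psi_p(\lambda)=f_\infty'(\lambda)$.

Suppose $Q_h(p)\neq0$. On the affine cone over $V$, the linearization of $\sigma$ at $p$ is block triangular. Its blocks are a zero for $U$ and the companion matrix of $\chi_p$. Passing to projective space, the eigenvalues of $v$ are:

* at a finite $p$, the roots of $\psi_p$;
* at an infinite $p$, the numbers $\mu-\lambda$ with $\psi_p(\mu)=0$, along $V_\infty$, and the number $-\lambda$, transverse to $V_\infty$.

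**Lemma 4.1.** *We have $Q_h(p)\ne0$ at every equilibrium. The eigenvalues at all the equilibria, taken together, are linearly independent over $\mathbb Q$.*

*Proof.* Let $C_1$ be the algebraic closure of the field generated by all the $a$ and $\lambda$. Let $\mathcal L$ be the space of forms of degree $d$ that vanish at all the equilibria. It has codimension $d+dh$ in the space of all forms. Comparing transcendence degrees shows that $Q$ is a generic point of $\mathcal L$ over $C_1$.

Put $e_p=h$ for finite $p$ and $e_p=h-1$ for infinite $p$. The construction of $\psi_p$ defines a linear map on $\mathcal L$. The coefficient of $T^{e_p}$ is the functional $\ell_p:G\mapsto G_h(p)$.

*Claim 1. This map is onto the polynomials of degree at most $e_p$.*

For finite $p$, the forms $U^{d-1}Y_i$ with $1\le i\le h$ give $T^i$. The form $Q$ gives a polynomial with value $f_0'(a)\ne0$ at $0$. For infinite $p$, the forms $Y_0^{d-2}(Y_0Y_{i+1}-Y_1Y_i)$ with $1\le i<h$ give $T^i-\lambda^i$. The form $Q$ gives a polynomial with value $f_\infty'(\lambda)\ne0$ at $\lambda$. This proves Claim 1, and shows that $Q_h(p)\ne0$.

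*Claim 2. If $p\ne q$ and $e_p,e_q\ge1$, then $\ell_p$ and $\ell_q$ are not proportional.*

If $p$ and $q$ are of different kinds, evaluate on $U^{d-1}Y_h$. If they are of the same kind, one of the forms above gives the value $1$ for both functionals. Proportionality would then imply $Q_h(p)=Q_h(q)$.

Now $Q$ is generic over $\mathbb Q(p,q)$ among the forms vanishing at $p$ and $q$. So every such form $G$ would satisfy $G_h(p)=G_h(q)$. Since $\pi(p)\ne\pi(q)$, there is a linear form $l$, not involving $Y_h$, that vanishes at $p$ but not at $q$. Let $l'$ be a linear form that involves $Y_h$ and vanishes at $q$. Then $G=l^{d-1}l'$ has $G_h(p)=0\ne G_h(q)$. This proves Claim 2.

Consider a rational linear relation among the eigenvalues. Fix $p$ with $e_p\ge1$. The hyperplane $\ell_p=0$ defines a valuation of $C_1(\mathcal L)$, which we extend to the algebraic closure. By Claim 1 and the Newton polygon, exactly one root of $\psi_p$ has negative value. The generic polynomial $\psi_p$ is irreducible, so by choosing the extension we can make this any prescribed root. By Claim 2, the roots of all other $\psi_q$ are integral.

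The eigenvalue attached to the prescribed root therefore has coefficient zero in the relation. This leaves only the eigenvalues $-\lambda$, and these are algebraically independent. ∎

### Invariant subvarieties

By (2.2), every branch of an invariant subvariety at an equilibrium is a coordinate subspace in the coordinates $\xi$. In particular, it is smooth.

Although $v$ has poles, Bott's localization argument [B] still applies, because $\sigma$ is regular.

**Lemma 4.2.** *Let $W\subseteq V$ be invariant of dimension $r$. Then $W$ contains an equilibrium. If $r\ge1$, then*
$$\sum_\Gamma\frac1{\det(v|_\Gamma)}=0. \tag{4.1}$$
*Here $\Gamma$ runs over the branches of $W$ at equilibria, and $\det(v|_\Gamma)$ is the product of the eigenvalues along $\Gamma$.*

*Proof.* If $f$ vanishes on $\pi(W)$, then $\sigma f$ vanishes on $W$. This settles the case $r=0$. For $r\ge1$, it shows that $\sigma=d\pi(w)$ for a holomorphic vector field $w$ on a smooth dense open subset $W^\circ\subseteq W$.

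Put $u=(U,Y_0,\dots,Y_{h-1})$ and $u^+=(0,Y_1,\dots,Y_h)$, and define
$$\omega=\partial\bar\partial\log\|u\|^2,\qquad \phi=\frac{\langle u^+,u\rangle}{\|u\|^2},\qquad \theta=\frac{\langle d\pi(\cdot),\sigma\rangle}{\|\sigma\|^2}.$$
The last formula uses the Fubini–Study metric. The objects $\omega$ and $\phi$ are smooth on $\mathbb P^{h+1}\setminus\{o\}$. So is the $(1,0)$-form $\theta$, away from the zeros of $\sigma$.

For a local holomorphic choice of homogeneous coordinates on $W^\circ$, we have $w(u)=u^++gu$ with $g$ holomorphic. Hence $w(\log\|u\|^2)=\phi+g$, and so $\iota_w\omega=\bar\partial\phi$. Also $\iota_w\theta=1$.

Put $D=\bar\partial-\iota_w$ and $\Theta=\theta\wedge\sum_{k\ge0}(\bar\partial\theta)^k$. On $W^\circ$ minus the equilibria we have
$$D^2=0,\qquad D(\omega+\phi)=0,\qquad D\Theta=-1.$$
Therefore $(\omega+\phi)^r=-D\big(\Theta\wedge(\omega+\phi)^r\big)$. In bidegree $(r,r)$ this says that $\omega^r=-d\beta$, where $\beta$ is the $(r,r-1)$-component of $\Theta\wedge(\omega+\phi)^r$.

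Let $\widetilde W$ be a resolution of the normalization of $W$ that is an isomorphism over its smooth locus. If $W$ contained no equilibrium, $\beta$ would be smooth on $\widetilde W$. Stokes' theorem would then give $\int_{\widetilde W}\omega^r=0$. This is impossible, because $\pi|_W$ is finite.

The $(r,r)$-component of $D\Theta=-1$ says that $\theta\wedge(\bar\partial\theta)^{r-1}$ is closed. This form is smooth on $\widetilde W$ except at one point for each branch $\Gamma$. Near that point, $w$ is holomorphic with a nondegenerate zero, and $\theta=\langle\cdot,w\rangle/\|w\|^2$ for a Hermitian metric.

By Bott's local computation, the integrals of this form over small spheres tend to $C_r/\det(v|_\Gamma)$, where $C_r\ne0$ depends only on $r$. Indeed, scaling reduces to a linear field and a constant metric, and a linear substitution gives the Bochner–Martinelli integral. Stokes' theorem now gives (4.1). ∎

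**Proposition 4.3.**

(a) *Every invariant $W\subset V$ with $0<\dim W<h$ lies in $V_\infty$.*

(b) *At a finite equilibrium, the only algebraic symmetry of $v$ is the identity.*

*Proof.* First let $h\ge2$. Consider the polynomials
$$c\,\big(\chi_0(Y_0-a)+\chi_1Y_1+\dots+\chi_hY_h\big)+G(Y_0-a,Y_1,\dots,Y_h).$$
Here $c\neq0$, $\sum\chi_iT^i=\prod_{l}(T-\alpha_l)$, and $G$ has only terms of degrees $2,\dots,d$. Let $S$ be the variety of all $(a,c,\alpha,G)$.

Solving for $Y_h$ gives a formal vector field with coefficients in $\overline{\mathbb Q}[S]$. The hypersurfaces $\alpha_j=k\alpha_i$ are irreducible, so Lemma 3.1 gives (R). The dimension of $S$ is the number of coefficients of $Q$. Hence $Q$, with any finite equilibrium and any ordering of its eigenvalues, is a generic point of $S$.

Proposition 3.3 now gives (b). It also shows that a subvariety $W$ as in (a) contains no finite equilibrium.

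Suppose that $W\not\subseteq V_\infty$, and put $r=\dim W$. No branch of $W$ lies in $V_\infty$, so each branch at an equilibrium contains the transverse direction. Thus (4.1) becomes
$$\sum_{q\text{ infinite}}B_q/\lambda_q=0. \tag{4.2}$$
Here $B_q$ is a sum with one term for each branch at $q$. Each term is a product of $r-1$ of the reciprocals of the roots of $\psi_q(T+\lambda_q)$. By Lemma 4.2, some infinite equilibrium $p$ lies on $W$.

Let $\kappa_i$ be the coefficient of $Y_0^{d-1}Y_i$ in $Q$, so that $\kappa_0=f_\infty(0)$. Take the $\kappa_0$-adic valuation on the field generated by the coefficients of $Q$. The reduction of $f_\infty$ has degree $dh$ and simple roots, one of which is $0$. Since $f_\infty$ is irreducible, we can extend the valuation to the algebraic closure so that $\lambda_p$ has positive value. All other $\lambda_q$ are then units.

For each $q$, the polynomial $\psi_q(T+\lambda_q)$ has integral coefficients, and its constant term $f_\infty'(\lambda_q)$ is a unit. So every $B_q$ is integral.

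For $q=p$, this polynomial reduces to $\kappa_1+\kappa_2T+\dots+\kappa_hT^{h-1}$, whose roots are algebraically independent. So $B_p$ is a unit. Exactly one term of (4.2) therefore has negative value, which is impossible. This proves (a).

Now let $h=1$. Part (a) is empty. For (b) we compare differential forms, as in [HI]. Put $y=Y_0/U$ and $y'=Y_1/U$. The form $\tau=dy/y'$ is dual to $v$. Its poles are exactly the equilibria. They are simple, and the residue at $p$ is $1/\alpha_p$, where $\alpha_p$ is the eigenvalue.

An algebraic symmetry gives a smooth projective curve with two nonconstant maps $\pi_1,\pi_2$ to $V$ such that $\pi_1^*\tau=\pi_2^*\tau$. A pole of this form has images $p,q$ and ramification indices $e_1,e_2$ with $e_1/\alpha_p=e_2/\alpha_q$. By Lemma 4.1, $p=q$ and $e_1=e_2$.

The divisor of $y'$ is supported on the equilibria, so $\pi_2^*y'=b\,\pi_1^*y'$ for a constant $b$. Hence $\pi_2^*y=b\,\pi_1^*y+b'$ with $b'$ constant. Evaluating above two finite equilibria gives $b=1$ and $b'=0$. So the symmetry is the identity. ∎

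## 5. Proof of Theorem A

Let $\mathcal X\subset\mathbb P^{h+1}_R$ be defined by the homogenization of $P$. It is smooth over $R$, with special fibre $V$. In particular, $P$ is absolutely irreducible.

By Lemma 4.1, the map $\pi:\mathcal X\to\mathbb P^h_R$ is étale at each equilibrium $p$. Setting $\delta f=\sigma f$ on affine coordinates $f$ of $\mathbb P^h$ makes $(\mathcal X,p)$ a marked system.

Identify a solution $y$ with the point $z=[1:y:\dots:y^{(h)}]$ of $\mathcal X$. Since $y^{(h)}$ is algebraic over $K(y,\dots,y^{(h-1)})$, the field $K(z)$ is a differential field. A tuple of solutions passes through every tuple of equilibria in its closure.

**Lemma 5.1.** *Let $m\ge1$, let $z_1,\dots,z_{m-1}$ be independent solutions, and let $z_m$ be any solution. For any equilibria $p_1,\dots,p_{m-1}$, there is an equilibrium $p_m$ such that $(z_1,\dots,z_m)$ passes through $(p_1,\dots,p_m)$.*

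*Proof.* The field $E=K(z_1,\dots,z_{m-1})$ is the fraction field of the regular local ring of $\mathcal X^{m-1}$ at $e'=(p_1,\dots,p_{m-1})$. For $m=1$ this ring is $R$. The derivation $\delta$ preserves all powers of the maximal ideal. So it is monotone for the discrete valuation $\nu$ given by the order of vanishing at $e'$.

Put $E'=E(z_m)$ and $r=\operatorname{trdeg}(E'/E)$. Let $y$ be the solution corresponding to $z_m$, and put $u=(1,y,\dots,y^{(h-1)})$. The closure of $[u]$ in projective space over the valuation ring of $\nu$ is flat, with special fibre of dimension $r$. Extend $\nu$ to $E'$ so that it dominates the local ring at a generic point of this fibre.

Let $u_l$ be a coordinate of least value. Among the ratios $u_i/u_l$ there are $g_1,\dots,g_r$ whose residues are algebraically independent over the residue field of $E$. So $\nu$ is the Gauss valuation on $E(g_1,\dots,g_r)$, and it is discrete on the finite extension $E'$.

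The coefficient of $Y_h^d$ in $P$ is a unit, so $\nu(y^{(h)})\ge\nu(u_l)$. It follows that $\nu(\delta g_i)\ge0$. On $E'$, write
$$\delta=\delta_0+\sum_i(\delta g_i)\,\partial/\partial g_i,$$
where $\delta_0$ extends $\delta|_E$ and kills the $g_i$. The derivations $\delta_0$ and $\partial/\partial g_i$ are monotone on $E(g_1,\dots,g_r)$. By Lemma 2.4 they are monotone on $E'$, and hence so is $\delta$.

Thus $\delta$ induces a derivation of the residue field of $E'$, and $z_m$ reduces to a horizontal point of $V$. Let $W$ be the closure of that point. The closure of $(z_1,\dots,z_m)$ contains $\{e'\}\times W$, and $W$ contains an equilibrium by Lemma 4.2. ∎

We now prove Theorem A, first for $L=K$. Let $z_1,\dots,z_m$ be distinct solutions, none algebraic over $K$.

**Step 1: one solution.** Suppose that $z_1$ has transcendence degree $r$ with $0<r<h$. By Lemma 5.1 it passes through an equilibrium $p$. By (2.2), the ideal $J$ is generated by $h-r$ of the $\xi_j$.

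The $\delta$-stable prime $(J,s)\cap\mathcal O$ defines an invariant subvariety $W\subset V$ through $p$. It contains a formal subspace of dimension $r$, and it lies in the $r$-dimensional special fibre of $\mathcal Z$. So $\dim W=r$, and Proposition 4.3(a) gives $W\subseteq V_\infty$.

Thus $p$ is infinite, and $x=U/Y_0$ lies in $(J,s)$. Since $\delta x=-(Y_1/Y_0)x$, statement (2.2) gives $(x)=(\xi_j)$ for some $j$. Then $\xi_j\in(J,s)$, so $\xi_j\in J$ and $x\in I$. This contradicts $U(z_1)=1$. Hence every nonalgebraic solution has transcendence degree $h$.

**Step 2: two solutions.** Suppose that $z_1,z_2$ are not independent. Fix a finite equilibrium $p$. By Lemmas 2.2 and 4.1, the closure $\mathcal Z$ contains no pair of equilibria $(p,q)$ with $q\ne p$. By Lemma 5.1, it therefore contains $(p,p)$.

The ideal of $\mathcal Z\cap(\{p\}\times V)$ at $(p,p)$ is $\delta$-stable. So the components of this fibre through $p$ are invariant subvarieties of $V$. None of them equals $V$, since $V$ contains other equilibria. None lies in $V_\infty$, since $p$ is finite. By Proposition 4.3(a), the point $(p,p)$ is isolated in the fibre.

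Proposition 4.3(b) and Lemma 2.3 now give $z_1=z_2$, a contradiction.

**Step 3: any number of solutions.** Let $m\ge3$, and assume by induction that any $m-1$ of the $z_i$ are independent. Choose three distinct equilibria $p,q,q'$. Apply Lemma 5.1 to
$$(p_1,\dots,p_{m-1})=(p,q,q',\dots,q').$$
Whatever $p_m$ is, at least one of $p$ and $q$ occurs exactly once in $(p_1,\dots,p_m)$. By Lemmas 4.1 and 2.2, the solutions $z_1,\dots,z_m$ are independent.

**Step 4: change of base field.** This step is standard. A tuple of distinct solutions, none algebraic over $K_0$, has a $K_0$-isomorphic copy that is independent from $K$ over $K_0$. So the result holds for $L=K_0$.

Now let $L\supseteq K_0$ be arbitrary, and let $\mathbf y$ be an $m$-tuple of distinct solutions, none algebraic over $L$. Take a Morley sequence $\mathbf y_1,\mathbf y_2,\dots$ in its type over $L^{\mathrm{alg}}$. All the entries of all these tuples are distinct, so they are independent over $K_0$.

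The canonical base of the type is definable over some initial segment $\mathbf y_1,\dots,\mathbf y_N$ [Pi, Chapter 1, Lemma 2.28]. Therefore $\mathbf y_{N+1}$, with its derivatives, has the same transcendence degree over $L$ as over $K_0\langle\mathbf y_1,\dots,\mathbf y_N\rangle$. The latter is $mh$. This proves Theorem A. ∎

*Proof of Corollary B.* In case 1, embed the coefficients in $\mathbb C$. In case 3, divide $P$ by a power of $t$.

For case 2, choose series in $\mathbb C[[s]]$ all of whose Taylor coefficients are jointly algebraically independent over $\mathbb Q$. These series are differentially independent. Indeed, write a differential relation in terms of $d/ds$, divide it by the largest possible power of $s$, and put $s=0$. This would give a nontrivial relation among the Taylor coefficients.

Any two differentially independent tuples of the same length generate isomorphic differential fields. So Theorem A applies. ∎

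## 6. Proof of Theorem C

We use the following statement from [J2, Theorems A and B]. For generic $v\in\Xi$ and any differential field $L\supseteq\mathbb C$, every solution of $v$ has transcendence degree $0$ or $n$ over $L$, and pairwise independent solutions are independent. In particular, the only irreducible invariant subvarieties of $X_0$ are $X_0$ itself and the zeros of $v$.

**Eigenvalues.** The family $\Xi$ realizes every $2$-jet at any point of $X_0$, and every pair of values at two distinct points $p,q$. Moreover, the fields vanishing at $p$ and $q$ realize every pair of characteristic polynomials.

For $H^0(X,T_X(dH))$ with $d$ large, these facts follow from Serre vanishing. For polynomial fields, only the last needs comment. Fields of degree at most two that vanish at $p$ and $q$ realize all pairs of linear parts $(B,B')$ with $B(q-p)=-B'(q-p)$. Since $n\ge2$, we can take $B$ and $-B'$ to be arbitrary companion matrices in a basis beginning with $q-p$.

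The variety of pairs $(v,p)$ with $v(p)=0$ is irreducible of dimension $\dim\Xi$. It dominates $\Xi$, because nondegenerate zeros occur. The variety of triples $(v,p,q)$ with two distinct zeros is also irreducible of dimension $\dim\Xi$. For generic $v$, every such pair or triple is therefore a generic point of its variety.

So a generic $v$ has zeros, and the eigenvalues at any one zero, or at any two distinct zeros, are algebraically independent. If $(v,v')$ is generic, the same holds for a zero of $v$ together with a zero of $v'$.

**Symmetries.** Choose étale coordinates on a dense affine open subset $X_1\subseteq X_0$, defined over $C_0$. Let $S$ be the variety of all $(v,p,g,\alpha)$ with $p\in X_1$, $v(p)=0$ and linear part $g\operatorname{diag}(\alpha)g^{-1}$. It is an affine bundle over $X_1\times\mathrm{GL}_n\times\mathbb A^n$. So $S$ and its hypersurfaces $\alpha_j=k\alpha_i$ are irreducible.

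The field of Lemma 3.1 has only linear and quadratic terms. Choose $v_0\in\Xi$ whose $1$-jet at $p$ is its linear part. Choose $w\in\Xi$ whose $2$-jet at $p$ is its quadratic part. After the coordinates centred at $p$ are multiplied by $c$, the field $v_0+cw$ converges coefficientwise to the field of Lemma 3.1 as $c\to\infty$. Its resonance is therefore obstructed for large $c$.

Thus (R) holds. By Proposition 3.3, a generic $v$ has no nontrivial algebraic symmetry at any of its zeros.

**Correspondences.** Let $v'=v$ be generic, or let $(v,v')$ be a generic pair. Suppose that $z_1$ and $z_2$ are nonconstant solutions of $v$ and $v'$ that are interalgebraic over $\mathbb C$. By Jaoui's theorem, it suffices to prove that $v'=v$ and $z_1=z_2$.

Fix a zero $p$ of $v$. The derivation is monotone on $\mathbb C(z_1)$ for the order of vanishing $\nu$ at $p$. Extend $\nu$ to $\mathbb C(z_1,z_2)$. The derivation remains monotone, by Lemma 2.4. We claim that the centre of $\nu$ on the second factor lies in $X_0$.

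In the polynomial case, suppose that the least value of a coordinate of $z_2$ is $-a<0$. The top-degree parts of the components of $v'$ have no common nontrivial zero. So the derivative of some coordinate has value $-da<-a$. This contradicts monotonicity.

In the projective case, $T_X(dH)$ is globally generated and $\dim H<n$. So the generic section $v'$ has no zero on $H$. Suppose that the centre lies on $H$, and let $f$ be a local equation of $H$. Then there is a local regular function $g$ for which $f^d\,v'(g)$ is a unit. Hence $\nu(\delta g)<0\le\nu(g)$, which is again a contradiction.

By monotonicity, the centre is invariant. It is a proper subvariety, because $\nu$ is nontrivial on $\mathbb C(z_2)$. So it is a zero $q$ of $v'$, and $(z_1,z_2)$ passes through $(p,q)$.

If $(v',q)\neq(v,p)$, Lemma 2.2 makes $z_1$ and $z_2$ independent, which is a contradiction. Thus $v'=v$ and $q=p$.

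The closure of $(z_1,z_2)$ has dimension $n$ and dominates the first factor. Its fibre over $p$ is therefore a proper invariant closed subset of $X_0$, and hence is finite. Lemma 2.3 gives $z_1=z_2$. ∎
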